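\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\cG}{\mathcal G}
\newcommand{\Br}{\mathfrak B}
\newcommand{\bU}{\mathbf U}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\title{Arithmetic monodromy of Hurwitz spaces\\ and of families of twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

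\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group. We prove that the Hurwitz family of $G$-covers of a fixed curve, for instance the projective line, has arithmetic monodromy once every nontrivial irreducible representation of $G$ is ramified at $4|G|$ points or more. The monodromy group is then as large, up to finite index, as the $G$-action and the intersection form allow. The argument also applies to local systems with infinite monodromy: the quadratic twists, at five or more moving points, of any irreducible self-dual integral local system form a family with arithmetic monodromy. The proof carries over to braid groups the method by which Grunewald, Larsen, Lubotzky and Malestein constructed arithmetic quotients of mapping class groups.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $Y\to C$ a connected branched $G$-cover of compact Riemann surfaces. Keep $C$ fixed and let the branch points move. A finite index subgroup of the braid group of $C$ then acts on $H_1(Y,\Z)$, and its image $\Gamma_Y$ is the monodromy group of the Hurwitz family through $Y$. It lies in the arithmetic group $\Sp_Y$ of those automorphisms of $H_1(Y,\Z)$ that commute with $G$, preserve the intersection form, and fix the $G$-invariant classes.

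Griffiths and Schmid \cite{GS} asked whether monodromy groups of algebraic families are arithmetic. For Hurwitz families the answer depends on the cover. It is yes for double covers of the line, by A'Campo \cite{AC}. It is no for certain cyclic covers of the line, by Deligne and Mostow \cite{DM}. Venkataramana \cite{V1,V2} proved that it is yes for totally ramified cyclic covers with many branch points. Here we settle the case of many branch points for all finite groups.

\begin{theorem}\label{thm:hurwitz}
Suppose that for every proper normal subgroup $G'$ of $G$, at least $4|G|$ branch points of $Y\to C$ have local monodromy outside $G'$. Then $\Gamma_Y$ has finite index in $\Sp_Y$.
\end{theorem}

The genus of $C$ is arbitrary. The number $4|G|$ only serves to force a certain configuration of discs, which is often present much earlier. For the classical Hurwitz spaces we get the following.

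\begin{theorem}\label{thm:simple}
Let $Y\to\PP^1$ be the Galois closure of a connected simply branched cover of degree $d\ge2$ and genus $g\geq 2$, so that $G=\Sym(d)$. Then $\Gamma_Y$ has finite index in $\Sp_Y$.
\end{theorem}

Both theorems come from a result on local systems whose monodromy group may be infinite. We fix the following data for the whole paper.
\begin{itemize}
\item A closed oriented surface $C$, a finite subset $P=P_0\sqcup P_1$ with $P_1\neq\emptyset$, and a base point $\ast$ in $C^\circ=C\setminus P$.
\item A finite-dimensional $\Q$-vector space $V$ with a nondegenerate form $(-,-)$, symmetric or alternating.
\item An irreducible representation $\rho:\pi_1(C^\circ,\ast)\to\GL(V)$ that preserves the form and a lattice. Its image is $\cG$ and its local system is $\V$.
\item A finite normal subgroup $M$ of $\cG$ such that the local monodromy at each point of $P_1$ lies in $M\setminus\{1\}$.
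\end{itemize}
The points of $P_1$ move and those of $P_0$ stay fixed. Let $\Br$ be the pure braid group of $P_1$ in $C\setminus(P_0\cup\{\ast\})$. The stabilizer $\Br_\rho$ of $\rho$ has finite index in $\Br$, and it acts on
\[
W=H^1(C,j_*\V),\qquad j:C^\circ\hookrightarrow C .
\]
We write $\Gamma$ for its image. The action commutes with the division algebra $A=\End_{\cG}(V)$ and preserves a nondegenerate form and a lattice in $W$. Let $\bU$ be the $\Q$-group of $A$-linear isometries of $W$, and let $\bU^1$ be the derived group of its identity component. We call a subgroup of $\bU(\Z)$ \emph{full} if it contains a finite index subgroup of $\bU^1(\Z)$.

\begin{theorem}\label{thm:many}
If $|P_1|\ge 4|M|$, then $\Gamma$ is full.
\end{theorem}

Nothing is assumed about the monodromy at $P_0$, and the bound does not involve the rank of $\V$. The case $M=\{\pm1\}$ is that of quadratic twists, and there we can do slightly better.

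\begin{theorem}\label{thm:twist}
Let $\rho_0$ be an irreducible representation of $\pi_1(C\setminus P_0)$ over $\Q$ that preserves a lattice and a nondegenerate symmetric or alternating form. Let $\chi:\pi_1(C^\circ)\to\{\pm1\}$ be nontrivial around every point of $P_1$, and put $\rho=\rho_0\otimes\chi$. If $|P_1|\ge5$, then $\Gamma$ is full.
\end{theorem}

For example, the quadratic twists of a non-isotrivial elliptic surface have monodromy of finite index in the integral orthogonal group of $W$. The theorem applies equally when the image of $\rho_0$ is itself thin.

\begin{corollary}\label{cor:finite}
Fix a finite group $G$. Let $Y$ run through all $G$-covers of $\PP^1$ and $V$ through the nontrivial irreducible $\Q$-representations of $G$. The resulting monodromy groups on $W$ that are not full fall into finitely many commensurability classes.
\end{corollary}

We turn to the main technical statement. A \emph{block} is a closed disc $D\subset C\setminus(P_0\cup\{\ast\})$ that meets $P_1$, whose boundary misses $P$, and such that $\rho(\partial D)=1$. We call $\rho$ \emph{redundant} if there are blocks $D,D',D''$ with the following properties.
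\begin{itemize}
\item[(R1)] $D$ and $D'$ are disjoint, and $\pi_1(C^\circ\setminus(D\cup D'))$ maps onto $\cG$.
\item[(R2)] $\partial D$ and $\partial D''$ meet in exactly two points, transversely, and the monodromy around the bigon $D\cap D''$ is nontrivial.
\end{itemize}

\begin{theorem}\label{thm:main}
If $\rho$ is redundant, then $\Gamma$ is full. Moreover, for each $p\in P_1$, the braids in $\Br_\rho$ that move only $p$ already have full image.
\end{theorem}

The proofs of Theorems \ref{thm:many} and \ref{thm:twist} verify redundancy, so in both of them a single moving point is enough.

For the line, the closest earlier results concern cyclic covers. Besides \cite{AC,DM,V1,V2}, these include the work of McMullen \cite{McM} and of Menet and Nguyen \cite{MN}. For a general finite group, Jain \cite{Ja} studied the monodromy modulo $\ell$. Arithmeticity was proved for unbranched covers with a redundancy property by Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM}, for covers that are trivial over a subsurface of genus two by Looijenga \cite{Lo}, and for some Kodaira fibrations by Salter and Tshishiku \cite{ST}. Landesman, Litt and Sawin \cite{LLS} computed the connected Zariski closure when the genus of $C$ is large in terms of $G$ and $C$ is allowed to vary. The results of \cite{GLLM,Lo,ST} and that computation all use handles of $C$, so they do not apply to the line.

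For families of twists, Katz \cite{Ka} determined the Zariski closure when the number of twisting points is large. Hall \cite{Ha} obtained big monodromy modulo $\ell$ under conditions on $\ell$ and on the local monodromy. As far as we know, arithmeticity was not known for general $G$ over the line, nor for the twists of a general local system. We prove nothing about covers with few branch points that are not redundant. Some hypothesis is necessary there, by \cite{DM}.

The key idea is that of \cite{GLLM}. A redundant piece of the cover singles out an isotropic submodule of the homology, and the mapping classes that preserve this piece act like a parabolic subgroup. The action of the Levi factor enlarges a few explicit unipotents to a lattice in the unipotent radical. Two opposite lattices then generate an arithmetic group, by a theorem of Raghunathan. In \cite{GLLM} the piece is a handle, and here it is a block. The use of discs with trivial boundary monodromy to produce unipotents is already present, for cyclic covers, in \cite{V1,V2,MN}, and unipotents of the same shape appear in \cite{Lo,ST}.

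Three steps need a different argument in our setting. First, the Gasch\"utz theory of \cite{GLLM} requires a finite cover. We replace it by the vanishing of the homology of $\cG$, which the finite normal subgroup $M$ provides (Lemma \ref{lem:span}). Second, the Levi factor is not known to be arithmetic. We use only the elements of it that come from a second block (Proposition \ref{prop:radical}). Third, a block has no evident dual. We find the opposite radical by proving that the Zariski closure is reductive (Lemma \ref{lem:opposite}).

Section \ref{sec:unitary} collects what we need about $\bU$. Section \ref{sec:sub} describes the submodules of $W$ attached to a block, and Section \ref{sec:push} computes the action of the braids that push a block around a loop. In Section \ref{sec:unip} we produce two opposite unipotent lattices. Theorems \ref{thm:main}, \ref{thm:many} and \ref{thm:twist} are proved in Section \ref{sec:image}, and the results on finite groups in Section \ref{sec:finite}.

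\subsection{Index of notation}

\noindent
$P_0$, $P_1$: the fixed and the moving points\\
$\cG$, $M$: the image of $\rho$, and a finite normal subgroup of it\\
$A$, $B$: the algebras $\End_\cG(V)$ and $\End_A(V)$\\
$W$, $\langle-,-\rangle$: the space $H^1(C,j_*\V)$ and its form\\
$\Gamma\subset\bU(\Z)$: the image of $\Br_\rho$\\
$D$, $E$, $\hat E$: a block, its exterior, and the exterior with the disc filled in\\
$I$, $W_D$, $W_E$: the submodules of $W$ carried by $\partial D$, $D$ and $E$\\
$\bP$, $\bN$: the stabilizer of $I$ in $\bU$, and its unipotent radical\\
$\nu$: the homomorphism $\bN(\Q)\to\Hom_A(I^\perp/I,I)$\\
$\varphi_w$: a braid that pushes $D$ around the loop $w$

\section{The module $W$ and its unitary group}\label{sec:unitary}

\subsection{The pairing on $W$}

The form on $V$ gives an intersection form $\langle-,-\rangle$ on $H_1(C^\circ;\V)$, of the opposite symmetry. By Poincar\'e duality, $W$ is the quotient of $H_1(C^\circ;\V)$ by the radical of this form. We use this description from now on. Homology with coefficients in the invariant lattice of $V$ gives a lattice in $W$, and $\Z$-points of subgroups of $\bU$ are taken with respect to it.

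An element of $\Br_\rho$ is represented by a diffeomorphism that lifts uniquely to an automorphism of $\V$ equal to the identity over $\ast$. This defines the action on $W$. To see that $\Br_\rho$ has finite index, note that $\rho$ modulo $M$ factors through $\pi_1(C\setminus P_0,\ast)$, on which $\Br$ acts trivially. So every translate of $\rho$ agrees with $\rho$ modulo $M$ on each of finitely many generators.

The algebra $A$ is stable under adjoints, and $\langle ax,y\rangle=\langle x,a^*y\rangle$ for $a\in A$. Hence the adjoint $f^*$ of an $A$-linear map $f$ is $A$-linear. The form on $W$ is the trace of an $A$-valued Hermitian or skew-Hermitian form. By the density theorem, the $\Q$-span of $\cG$ is $B=\End_A(V)$. Since $M$ is normal and nontrivial and $V$ is irreducible, $V^M=0$.

Let $K$ be the subfield of the center of $A$ fixed by $*$. The group $\bU^1$ is the restriction of scalars of a special unitary, symplectic or special orthogonal $K$-group. Suppose that the Witt index of $W$ over $A$ is at least $2$. Then this $K$-group has $K$-rank at least $2$ and is absolutely almost simple, with one exception: $A=K$, the form on $W$ is symmetric, and $\dim_KW=4$. (See \cite[Section 2.3]{PR}.) We say that $\bU^1$ has \emph{higher rank} if the Witt index is at least $2$ and we are not in the exceptional case.

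\subsection{Parabolic subgroups}

Let $I\subset W$ be a nonzero isotropic $A$-submodule with $I^\perp\ne I$, and let $\bP\subset\bU$ be its stabilizer. The unipotent radical $\bN\subset\bU^1$ of $\bP$ consists of the elements of $\bU$ that act trivially on $I$ and on $I^\perp/I$. Restricting $n-1$ to $I^\perp$ defines a homomorphism
\[
\nu:\bN(\Q)\longrightarrow\Hom_A(I^\perp/I,\,I).
\]

\begin{lemma}\label{lem:N}
\begin{itemize}
\item[(a)] A subgroup of $\bN(\Z)$ whose image under $\nu$ spans $\Hom_A(I^\perp/I,I)$ over $\Q$ has finite index in $\bN(\Z)$.
\item[(b)] Let $L\subset W$ be an $\bN(\Q)$-invariant $\Q$-subspace. If $L\not\subset I$, then $L\supset I$. If $L\not\subset I^\perp$, then $L\supset I^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $W=I\oplus W_0\oplus J$, with $J$ isotropic and dual to $I$, and $W_0=(I+J)^\perp\neq0$. The Lie algebra of $\bN$ consists of the endomorphisms $\mu-\mu^*+z$, where $\mu\in\Hom_A(W_0,I)$, $z\in\Hom_A(J,I)$ and $z^*=-z$. Here $\mu$ and $z$ are extended by zero to $W$, and $\mu^*$ runs through $\Hom_A(J,W_0)$. We have
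\[
[\mu_1-\mu_1^*,\ \mu_2-\mu_2^*]=\mu_2\mu_1^*-(\mu_2\mu_1^*)^* .
\]
The products $\mu_2\mu_1^*$ span $\Hom_A(J,I)$, so these brackets span the space of all $z$. Thus $\nu$ is the abelianization of $\bN$. A subgroup as in (a) is therefore Zariski dense in $\bN$, and a Zariski dense subgroup of a unipotent arithmetic group has finite index.

For (b), note that $L$ is stable under the Lie algebra. If $x\in L$ lies in $I^\perp\setminus I$, then $\mu(x)$ is an arbitrary element of $I$, because $A$ is a division algebra. So $L\supset I$. If $x\in L$ lies outside $I^\perp$, then $\mu^*(x)$ is an arbitrary element of $W_0$. So $L\cap I^\perp$ maps onto $I^\perp/I\ne0$. By the first case $L$ contains $I$, and hence $I^\perp$.
\end{proof}

\subsection{Opposite unipotent radicals}

We use two published theorems. In both, $\bG$ is a connected absolutely almost simple group over a number field $K$, of $K$-rank at least $2$.

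\begin{theorem}[Raghunathan \cite{Ra}; see also \cite{V0}]\label{thm:ragh}
Let $\bY^+$ and $\bY^-$ be the unipotent radicals of two opposite minimal parabolic $K$-subgroups of $\bG$. A subgroup of $\bG(\mathcal O_K)$ that contains finite index subgroups of both $\bY^+(\mathcal O_K)$ and $\bY^-(\mathcal O_K)$ has finite index.
\end{theorem}

\begin{theorem}[Margulis \cite{Ma}]\label{thm:marg}
A normal subgroup of an arithmetic subgroup of $\bG(K)$ is either central in $\bG$ or of finite index.
\end{theorem}

The first is usually stated for simply connected $\bG$, and the general case follows by passing to the simply connected cover. We need it for parabolic subgroups that are not minimal. This extension is known (compare \cite{V1,BM}), and we include the short deduction.

\begin{lemma}\label{lem:gen}
Suppose that $\bU^1$ has higher rank. Let $\bN^+$ and $\bN^-$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups of $\bU^1$. If $\Lambda\subset\bU^1(\Z)$ contains finite index subgroups of $\bN^+(\Z)$ and $\bN^-(\Z)$, then it has finite index.
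\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $\bU^1$ over $\Q$, which is simple. Let $\mathfrak k$ be the set of nilpotent $\xi\in\mathfrak g$ with $\exp(k\xi)\in\Lambda$ for some integer $k\ge1$. For a unipotent $\Q$-subgroup $\bY$, Malcev's theory shows that $\mathfrak k\cap\Lie\bY$ is the Lie algebra of the Zariski closure of $\Lambda\cap\bY$. In particular it is a subalgebra.

The two parabolic subgroups come from a grading $\mathfrak g=\bigoplus\mathfrak g_j$, and $\mathfrak g_j\subset\mathfrak k$ for $j\neq0$. The subspace $\sum_{j\ne0}(\mathfrak g_j+[\mathfrak g_j,\mathfrak g_{-j}])$ is a nonzero ideal, so it is all of $\mathfrak g$. Take roots with respect to a maximal $\Q$-split torus of the common Levi factor. If $\alpha$ is a root of degree $0$, it follows that $\mathfrak g_\alpha$ is spanned by the spaces $[\mathfrak g_\beta,\mathfrak g_{\alpha-\beta}]$ with $\beta$ of nonzero degree. The roots $\beta$ and $\alpha-\beta$ are linearly independent, so their root spaces lie in the Lie algebra of a single unipotent $\Q$-subgroup. Hence $[\mathfrak g_\beta,\mathfrak g_{\alpha-\beta}]\subset\mathfrak k$, and so $\mathfrak g_\alpha\subset\mathfrak k$.

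All root spaces thus lie in $\mathfrak k$. So $\Lambda$ meets the unipotent radicals of two opposite minimal parabolic subgroups in Zariski dense subgroups, and Theorem \ref{thm:ragh} applies.
\end{proof}

\section{Submodules of $W$}\label{sec:sub}

Let $D$ be a block. Put $D^\circ=D\setminus P$ and $E=C^\circ\setminus\operatorname{int}D$. A path from $\ast$ identifies the flat sections of $\V$ over $\partial D$ with $V$. Define
\[
i:V\to W,\qquad i(v)=[\partial D\otimes v],
\]
and let $I$ be the image of $i$. Let $W_D$ and $W_E$ be the images in $W$ of $H_1(D^\circ;\V)$ and $H_1(E;\V)$. The same objects for a block $D'$ carry a prime.

\begin{lemma}\label{lem:split}
The submodule $I$ is isotropic, $I^\perp=W_D+W_E$, and $W_D\cap W_E=I$. The module $I^\perp/I$ is the orthogonal direct sum of the nondegenerate submodules $W_D/I$ and $W_E/I$.
\end{lemma}

\begin{proof}
Clearly $I\subset W_D\cap W_E$ and $W_D\perp W_E$. In the Mayer--Vietoris sequence
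\[
H_1(D^\circ;\V)\oplus H_1(E;\V)\to H_1(C^\circ;\V)\to H_0(\partial D;\V)=V,
\]
the second map is intersection with $\partial D$, which is $\pm i^*$. So $I^\perp=W_D+W_E$. The remaining statements follow because $I^\perp/I$ is nondegenerate.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose that $D$ and $D'$ satisfy {\rm(R1)}. Then $I$ and $I'$ are nonzero and orthogonal, and $I\cap I'=0$. The group $\bU^1$ has higher rank.
\end{lemma}

\begin{proof}
Orthogonality holds because the discs are disjoint. Let $M_D\subset M$ be the monodromy group of $D^\circ$, and let $V_D$ be the span of the subspaces $(g-1)V$ with $g\in M_D$. Since $M_D$ is finite and nontrivial, $V_D$ is nonzero and nondegenerate.

Cut $C^\circ$ along both boundary circles. By (R1), $H_0(E\cap E';\V)=0$. The Mayer--Vietoris sequence then shows that $(i^*,i'^*):W\to V\oplus V$ has image $V_D\oplus V_{D'}$. A map and its adjoint have the same rank. So $\dim I=\dim V_D$, $\dim I'=\dim V_{D'}$, and the sum $I+I'$ is direct.

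The Witt index is therefore at least $2$. If $A=K$ and the form on $W$ is symmetric, then the form on $V$ is alternating. In that case $V_D$ and $V_{D'}$ have even dimension over $K$, and the Witt index is at least $4$.
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that $D$ and $D''$ satisfy {\rm(R2)}. Then there is $T\in\Gamma$ with $TI\not\subset I^\perp$.
\end{lemma}

\begin{proof}
The Dehn twist about $\partial D''$ lies in $\Br_\rho$, because $D''$ contains only moving points and $\rho(\partial D'')=1$. By the Picard--Lefschetz formula it acts as $T=1\pm i''\,i''^*$.

The circles $\partial D$ and $\partial D''$ meet in two points of opposite sign. Identify the flat sections over both circles with $V$ at one of these points. Then $i''^*i=\pm(1-s)$, where $s\in M\setminus\{1\}$ is the monodromy around the bigon, taken in a suitable direction. Hence
\[
\langle T\,i(v),\,i(v')\rangle=\pm\big((1-s)v,\,(1-s)v'\big).
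\]
Since $s$ has finite order, $(1-s)V$ is a nonzero nondegenerate subspace. So the right side is not identically zero.
\end{proof}

\section{The image of the braids that push a block}\label{sec:push}

Let $\hat E=E\cup D$, so that the punctures inside $D$ have been filled in. As $\rho(\partial D)=1$, the local system $\V|_E$ extends to $\hat E$. We denote the extension by $\V$ too. Fix a point $d$ inside $D$, and let $R$ be the subgroup of $\pi_1(\hat E\setminus\{\ast\},d)$ on which the monodromy of $\V$ is trivial. For $w\in R$ define the $A$-linear map
\[
f_w:V\to H_1(\hat E;\V),\qquad f_w(v)=[w\otimes v].
\]
Then
\begin{equation}\label{eq:f}
f_{ww'}=f_w+f_{w'},\qquad f_{gwg^{-1}}=f_w\circ\rho(g)^{-1}
\end{equation}
for $w,w'\in R$ and any loop $g$. Intersection in $\hat E$ defines the adjoint $f_w^*:H_1(E;\V)\to V$.

Choose a compactly supported isotopy $\varphi_t$ of $\hat E\setminus\{\ast\}$ that starts at the identity, carries $d$ along $w$, and ends with a map equal to the identity on $D$. It moves the points of $P_1\cap D$, and so defines a braid $\varphi_w\in\Br$. This braid depends on the isotopy only up to powers of the Dehn twist about $\partial D$.

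\begin{lemma}\label{lem:push}
The braid $\varphi_w$ lies in $\Br_\rho$. It fixes $W_D$ pointwise, and
\[
\varphi_w(x)=x\pm i(f_w^*x)\qquad\text{for }x\in H_1(E;\V).
\]
\end{lemma}

\begin{proof}
Parallel transport lifts the isotopy to the local system on $\hat E$, and the lift is the identity over $\ast$. At time $1$ it acts over $D$ by the monodromy of $w$, which is trivial. So its restriction to $E$ glues with the identity of $\V|_{D^\circ}$. This proves the first two claims.

Represent $x$ by a cycle $c$ in $E$. The track of $c$ under the isotopy is a $2$-chain in $\hat E$ with boundary $\varphi_1(c)-c$. Therefore $\varphi_w(x)-x=i(v)$, where $v$ is the class of the track in
\[
H_2(\hat E,E;\V)\cong H_2(\hat E,\hat E\setminus\{d\};\V)\cong V .
\]
Put $\bar w(t)=\varphi_t^{-1}(d)$, and assume that $c$ is transverse to this loop. The track passes through $d$ exactly at the pairs $(y,t)$ with $y\in c$ and $y=\bar w(t)$. Each such pair contributes, with the sign of the intersection, the coefficient of $c$ at $y$ transported to $d$ along the path $s\mapsto\varphi_s(y)$, $0\le s\le t$.

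The map $(s,u)\mapsto\varphi_s\varphi_u^{-1}(d)$ on the triangle $0\le s\le u\le t$ is constant on the side $s=u$. So this path is homotopic to the reverse of $\bar w|_{[0,t]}$. Taking $t=1$ shows also that $\bar w$ is homotopic to $w^{-1}$. Hence $v=\pm f_w^*x$.
\end{proof}

Lemmas \ref{lem:split} and \ref{lem:push} use nothing about the local system except $\rho(\partial D)=1$. We will need this remark in Section \ref{sec:finite}. The next lemma is where the subgroup $M$ enters.

\begin{lemma}\label{lem:span}
Suppose that $\pi_1(E)$ maps onto $\cG$. Then the maps $f_w$, $w\in R$, span $\Hom_A(V,H_1(\hat E;\V))$ over $\Q$. Consequently the $f_w^*$ span $\Hom_A(W_E/I,V)$.
\end{lemma}

\begin{proof}
Put $\hat\pi=\pi_1(\hat E)$, and let $\hat R$ be the kernel of $\hat\pi\to\cG$. The group $R$ maps onto $\hat R$. The functor $\Hom_A(V,-)$ is exact, so
\[
\Hom_A(V,H_1(\hat E;\V))=H_1(\hat\pi;B),
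\]
where $\hat\pi$ acts on $B=\End_A(V)$ by left multiplication. There is an exact sequence
\[
H_1(\hat R;\Q)\otimes B\longrightarrow H_1(\hat\pi;B)\longrightarrow H_1(\cG;B),
\]
and its first map sends $w\otimes b$ to $f_w\circ b$.

The group $M$ is finite and $V^M=0$, so $H_q(M;B)=0$ for all $q\geq0$. By the Hochschild--Serre spectral sequence, $H_1(\cG;B)=0$. Thus the maps $f_w\circ b$ span. Since $\cG$ spans $B$, formula \eqref{eq:f} shows that the $f_w$ alone span.

For the last claim, the surjection $H_1(E;\V)\to W_E/I$ preserves the forms and has nondegenerate target. Its kernel is therefore the radical. The map $H_1(E;\V)\to H_1(\hat E;\V)$ is also onto and preserves the forms. Hence each $f_w^*$ factors through $W_E/I$. Conversely, every $A$-linear map $W_E/I\to V$ is adjoint to some $A$-linear map $V\to H_1(\hat E;\V)$.
\end{proof}

\section{Generating unipotents in the image}\label{sec:unip}

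In this section $\rho$ is redundant and $D,D',D''$ are as in the definition. By Lemma \ref{lem:two}, $I\ne0$ and $I^\perp\supset I\oplus I'\neq I$. So Lemma \ref{lem:N} applies to $I$, and likewise to $I'$. Let $\bN$ and $\bN'$ be the two unipotent radicals.

\subsection{The radical $\bN$}

\begin{prop}\label{prop:radical}
The group $\Gamma$ contains finite index subgroups of $\bN(\Z)$ and of $\bN'(\Z)$.
\end{prop}

\begin{proof}
Condition (R1) is symmetric, so it suffices to treat $\bN$. Let $S$ be the $\Q$-span of $\nu(\Gamma\cap\bN)$. By Lemma \ref{lem:N}(a) we must show that $S=\Hom_A(I^\perp/I,I)$.

By Lemmas \ref{lem:split} and \ref{lem:push}, $\varphi_w$ lies in $\bN$. The map $\nu(\varphi_w)$ is zero on $W_D/I$ and equals $\pm i f_w^*$ on $W_E/I$. Lemma \ref{lem:span} now gives:
\begin{equation}\label{eq:S}
S\text{ contains every $A$-linear map $I^\perp/I\to I$ that vanishes on }W_D/I .
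\end{equation}
The same reasoning applies to $D'$. Since $\nu$ is a homomorphism, it gives the following.
\begin{equation}\label{eq:second}
\begin{minipage}{0.85\textwidth}
For every $A$-linear map $\mu':W_{E'}/I'\to I'$ there are an integer $k\ge1$ and a product $\psi$ of pushes of $D'$ such that $\psi(x)=x+k\mu'(x)$ for all $x\in W_{E'}$.
\end{minipage}
\end{equation}

It remains to show that restriction maps $S$ onto $\Hom_A(W_D/I,I)$. We have $W_D\subset W_{E'}$ and $I'\subset W_E$. Hence $W_D\cap I'\subset I\cap I'=0$. Fix a nonzero $u'\in I'$. Let $\lambda:W_D/I\to A$ be any $A$-linear map. We can choose $\mu'$ in \eqref{eq:second} with $\mu'(x)=\lambda(x)u'$ for $x\in W_D$.

The resulting element $\psi\in\Gamma$ fixes $I$ pointwise. So it normalizes $\bN$, and $\nu(\psi^{-1}n\psi)=\nu(n)\circ\psi$. Therefore $S\circ\psi\subset S$.

Now let $u\in I$ be arbitrary. The vector $u'$ is nonzero in $W_E/I$. So by \eqref{eq:S} there is $\mu\in S$ that vanishes on $W_D/I$ and sends $u'$ to $u$. Then $\mu\circ\psi$ lies in $S$, and its restriction to $W_D/I$ is $x\mapsto k\lambda(x)u$. Such maps span $\Hom_A(W_D/I,I)$.
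\end{proof}

\subsection{The opposite radical}

\begin{lemma}\label{lem:irr}
The action of $\Gamma$ on $W$ is irreducible over $\Q$.
\end{lemma}

\begin{proof}
Let $L\neq0$ be an invariant subspace. By Proposition \ref{prop:radical} it is invariant under $\bN(\Q)$ and $\bN'(\Q)$. If $L\subset I$, then $L\not\subset I'$, and Lemma \ref{lem:N}(b) gives $I'\subset L\subset I$. This contradicts Lemma \ref{lem:two}. So $L\not\subset I$, and hence $L\supset I$. Then $L\supset TI$, with $T$ as in Lemma \ref{lem:cross}. Thus $L\not\subset I^\perp$, and so $L\supset I^\perp$.

If $L^\perp$ were nonzero, the same argument would give $L^\perp\supset I^\perp$, that is, $L\subset I$. We have excluded this, so $L=W$.
\end{proof}

\begin{lemma}\label{lem:opposite}
There is $\gamma\in\Gamma$ with $\gamma I\cap I^\perp=0$.
\end{lemma}

\begin{proof}
Let $\bH$ be the identity component of the Zariski closure of $\Gamma$. The fixed space of its unipotent radical is nonzero, rational and $\Gamma$-invariant. By Lemma \ref{lem:irr} that radical is trivial. So $\bH$ is reductive, and the trace form of $W$ is nondegenerate on $\mathfrak h=\Lie\bH$.

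Write $\mathfrak u,\mathfrak p,\mathfrak n$ for the Lie algebras of $\bU,\bP,\bN$. The trace form gives a linear map $\mathfrak u\to\mathfrak n^*$ with kernel $\mathfrak p$. By Proposition \ref{prop:radical}, $\mathfrak n\subset\mathfrak h$. Nondegeneracy on $\mathfrak h$ then implies that $\mathfrak h$ maps onto $\mathfrak n^*$. Hence $\mathfrak h+\mathfrak p=\mathfrak u$, and $\bH\bP^\circ$ is dense in the identity component $\bU^\circ$.

Let $\Omega\subset\bU^\circ$ be the set of $g$ for which the pairing between $gI$ and $I$ is nondegenerate. It is open and stable under right multiplication by $\bP^\circ$. It is also nonempty. Indeed, write $W=I\oplus W_0\oplus J$ as in Lemma \ref{lem:N}. Some isometry takes $I$ to $J$. The isometry group of $W_0\ne0$ meets every geometric component of $\bU$, so after extending scalars we can correct this isometry to lie in $\bU^\circ$.

It follows that $\Omega\cap\bH$ is a nonempty open subset of $\bH$. It meets the dense subgroup $\Gamma\cap\bH$.
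\end{proof}

\section{The image of the braid group}\label{sec:image}

\subsection{Proof of Theorem \ref{thm:main}}

Take $\gamma$ as in Lemma \ref{lem:opposite}. The isotropic submodules $I$ and $\gamma I$ are dual to each other, so their stabilizers are opposite parabolic subgroups. The unipotent radicals are $\bN$ and $\gamma\bN\gamma^{-1}$. By Proposition \ref{prop:radical}, $\Gamma$ contains finite index subgroups of the integral points of both. The group $\bU^1$ has higher rank by Lemma \ref{lem:two}. So Lemma \ref{lem:gen} shows that $\Gamma$ is full.

Now fix $p\in P_1$. The braids that move only $p$ form the kernel of the homomorphism that forgets $p$. Those in $\Br_\rho$ therefore have as image a normal subgroup $\Gamma_p$ of $\Gamma$. By Theorem \ref{thm:marg} it is enough to find a nontrivial element of $\Gamma_p$ in $\bN$ or $\bN'$. The rest of the argument uses only (R1), so we may assume that $p\notin D$.

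Let $x$ be a loop in $\hat E\setminus\{\ast\}$, based at $d$, that is freely homotopic to a small circle around $p$. Put $m=\rho(x)$. For $r\in R$, the loop $w=xrx^{-1}r^{-1}$ lies in $R$ and becomes null-homotopic when $p$ is filled in. So after we forget $p$, the braid $\varphi_w$ becomes a power of the twist about $\partial D$. Changing the isotopy if necessary, we may assume that this power is trivial. Then $\varphi_w\in\Gamma_p$.

By \eqref{eq:f}, $f_w^*=(m-1)f_r^*$. As $r$ varies, the images of the maps $f_r^*$ span $V$, by Lemma \ref{lem:span} and because $W_E/I\ne0$. As $x$ varies, $m$ runs through a nontrivial conjugacy class of $\cG$. So the subspaces $(m-1)V$ span a nonzero invariant subspace, which must be $V$. Since $i\neq0$, we get $if_w^*\ne0$ for some choice of $x$ and $r$. This $\varphi_w$ is the required element. \qed

\subsection{Proof of Theorem \ref{thm:many}}\label{sec:count}

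We show that $\rho$ is redundant. Put $m=|M|$ and $n=|P_1|\geq 4m$. Choose a disc $\Delta$ that contains $P_1$ and misses $P_0\cup\{\ast\}$, and choose a standard system of meridians in it. Let $g_1,\dots,g_n\in M\setminus\{1\}$ be their monodromies. Let $\cG_0$ be the monodromy group of $C^\circ\setminus\Delta$.

The group $\cG$ is generated by $\cG_0$ and the $g_j$, so $[\cG:\cG_0]\le m$. Each time we adjoin to a subgroup an element outside it, the index is at least halved. So $\cG$ is generated by $\cG_0$ and some $k\le\log_2m$ of the $g_j$. The Hurwitz move $(g,g')\mapsto(g',g'^{-1}gg')$ is a change of the system of meridians, and it brings $g'$ forward unchanged. We may therefore assume that $\cG$ is generated by $\cG_0$ and $g_1,\dots,g_k$.

Draw the points on a line in $\Delta$. Since $n-k\ge3m-1$, we can form the products
\[
s_j=g_{k+1}\cdots g_{k+j}\in M,\qquad 0\le j\le 3m-1 .
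\]
Consecutive terms are distinct. If $a<c$ and $s_a=s_c$, then the round disc $D(a,c)$ around the points numbered $k+a+1,\dots,k+c$ is a block.

We use an elementary fact of Davenport and Schinzel \cite{DS}. A sequence in $m$ symbols, with no two equal neighbors and no subsequence $x,y,x,y$ with $x\neq y$, has at most $2m-1$ terms. Applied to $s_0,\dots,s_{2m-1}$, it gives indices
\[
a<b<c<e\le2m-1\qquad\text{with}\qquad s_a=s_c\ne s_b=s_e .
\]
Put $D=D(a,c)$ and $D''=D(b,e)$. Their intersection is a bigon with monodromy $s_b^{-1}s_c\ne1$, so (R2) holds.

Two of the $m+1$ terms $s_{2m-1},\dots,s_{3m-1}$ are equal. They define a block $D'$ disjoint from $D$. The complement of $D\cup D'$ contains $C^\circ\setminus\Delta$ and the first $k$ meridians, so (R1) holds. Theorem \ref{thm:main} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:twist}}

The representation $\rho=\rho_0\otimes\chi$ is irreducible, and its local monodromy at each point of $P_1$ is $-1$. So we may take $M=\{\pm1\}$. Draw the moving points $p_1,p_2,\dots$ on a line in $\Delta$. Let $D$, $D''$ and $D'$ be the round discs around $\{p_2,p_3\}$, $\{p_3,p_4\}$ and $\{p_4,p_5\}$. They are blocks, and the monodromy around $D\cap D''$ is $-1$. The group $\cG$ is generated by $\cG_0$ and the meridian of $p_1$. So $\rho$ is redundant. \qed

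\section{Finite groups and Hurwitz families}\label{sec:finite}

Let $Y\to C$ be a connected $G$-cover with branch locus $P$ and monodromy $\pi_1(C^\circ,\ast)\to G$. We take $\Gamma_Y$ to be the image of the group of pure braids of $P$ in $C\setminus\{\ast\}$ that fix this homomorphism. Other conventions for the Hurwitz space change $\Gamma_Y$ only within its commensurability class.

\subsection{The isotypic components}

Each irreducible $\Q$-representation $V$ of $G$ has an invariant lattice and an invariant positive definite form. Write $A_V$, $B_V$, $W_V$, $\bU_V$ for the corresponding objects. The group $H_1(Y,\Q)$ is the quotient of $H_1(C^\circ;\Q[G])$ by the radical of the intersection form. Also $\Q[G]=\bigoplus_VB_V$. By Morita equivalence, the centralizer of $G$ in $\Sp(H_1(Y,\Q))$ is $\prod_V\bU_V(\Q)$. Hence $\Sp_Y$ is commensurable with $\prod_{V\ne\Q}\bU_V(\Z)$.

Each $\bU_V^1(\Z)$ has finite index in $\bU_V(\Z)$, by the following argument from \cite{GLLM}. The reduced norm of an element of $\bU_V(\Z)$ is an algebraic integer $u$ in a cyclotomic field, and $u\bar u=1$. By Kronecker's theorem $u$ is a root of unity. The elements of reduced norm $1$ form $\bU^1_V$.

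For nontrivial $V$ we apply the earlier sections with $M=\cG$ equal to the image of $G$, and with $P_1=P_1(V)$ the set of branch points whose local monodromy acts nontrivially on $V$. The projection of $\Gamma_Y$ to $\bU_V$ contains a finite index subgroup of the group $\Gamma$ attached to these data. The next proposition separates the factors from one another.

\begin{prop}\label{prop:product}
Let $V$ be nontrivial, and suppose that the projection of $\Gamma_Y$ to $\bU_V$ is full. Suppose that there are disjoint blocks $D,D'$ for $V$ whose boundaries have trivial monodromy in $G$, and that $\pi_1(C^\circ\setminus(D\cup D'))$ maps onto $G$. Then $\Gamma_Y$ contains a finite index subgroup of $\bU_V^1(\Z)$ that acts trivially on $W_{V'}$ for every $V'\ne V$.
\end{prop}

\begin{proof}
Let $R_G\subset\pi_1(\hat E\setminus\{\ast\})$ be the subgroup of loops with trivial monodromy in $G$. For $w\in R_G$ the braid $\varphi_w$ preserves the $G$-cover, by the proof of Lemma \ref{lem:push}. Write $f_w^{V'}$ for the map $f_w$ attached to $V'$. By Shapiro's lemma, the tuples $(f^{V'}_w)_{V'}$ with $w\in R_G$ span
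\[
H_1(\hat E;\Q[G])=\bigoplus_{V'}H_1(\hat E;B_{V'}).
\]
Let $R_V$ be the subgroup of those $w\in R_G$ with $f_w^{V'}=0$ for all $V'\neq V$. Then the maps $f_w^V$, $w\in R_V$, span $H_1(\hat E;B_V)$. So the conclusions \eqref{eq:S} and \eqref{eq:second} hold in $W_V$ even if we use only pushes along $R_V$, and along the analogous group $R'_V$ for $D'$.

Choose nonzero vectors $u\in I$ and $u'\in I'$ in $W_V$. We have $u\in W_{E'}\setminus I'$. By \eqref{eq:second}, some product $\psi$ of pushes of $D'$ along $R_V'$ satisfies $\psi(u)=u+ku'$ with $k\ge1$. We have also $u'\in W_E\setminus I$, so some $\varphi_w$ with $w\in R_V$ moves $u'$. This $\varphi_w$ fixes $u$. Hence the commutator $c=\psi\varphi_w\psi^{-1}\varphi_w^{-1}$ is nontrivial on $W_V$. It lies in $\bU^1_V$. It is not central there, since a central element is semisimple, while both $\varphi_w$ and $c\varphi_w$ are unipotent.

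Now let $V'\ne V$, and work in $W_{V'}$. By Lemmas \ref{lem:split} and \ref{lem:push}, $\varphi_w$ is the identity on $I^\perp$. So $\varphi_w-1$ has image in $I$. In the same way $\psi-1$ vanishes on $I'^\perp$ and has image in $I'$. As $I\perp I'$, the two elements commute, and $c$ acts trivially on $W_{V'}$.

Consider the elements of $\Gamma_Y$ that project into $\bU_V^1$ and act trivially on all the other components. Their projections form a normal subgroup of an arithmetic subgroup of $\bU_V^1$, and this normal subgroup contains $c$. It has finite index by Theorem \ref{thm:marg}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hurwitz}}

Let $V$ be nontrivial. Its kernel is a proper normal subgroup, so $|P_1(V)|\ge4|G|$. By Theorem \ref{thm:many}, the projection of $\Gamma_Y$ to $\bU_V$ is full.

To find the blocks required in Proposition \ref{prop:product}, take a disc $\Delta$ containing all the branch points. As in Section \ref{sec:count}, use Hurwitz moves to bring forward at most $\log_2|G|$ meridians that generate $G$ together with the loops outside $\Delta$. Place the remaining points of $P_1(V)$ directly after them. There are at least $2|G|$ such points. Any $|G|$ consecutive ones contain a nonempty interval whose monodromies have product $1$ in $G$. This gives $D$ and $D'$.

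So Proposition \ref{prop:product} applies to every nontrivial $V$. Thus $\Gamma_Y$ contains a finite index subgroup of $\prod_{V\neq\Q}\bU_V^1(\Z)$, and therefore of $\Sp_Y$. \qed

\subsection{Proof of Theorem \ref{thm:simple}}

By Clebsch's theorem \cite{Cl}, we can number the sheets and choose the meridians so that the local monodromies are
\[
\underbrace{(1\,2),\dots,(1\,2)}_{2g+2},\ (2\,3),(2\,3),\ \dots,\ (d-1\ d),(d-1\ d).
\]
Let $D$, $D''$ and $D'$ be the round discs around the points numbered $\{1,2\}$, $\{2,3\}$ and $\{3,4\}$. Their boundaries have trivial monodromy in $G$. Since $2g+2\geq6$, the meridians outside $D\cup D'$ generate $\Sym(d)$.

A transposition acts nontrivially on every nontrivial irreducible representation $V$. So each such $V$ is redundant, and satisfies the hypotheses of Proposition \ref{prop:product} by Theorem \ref{thm:main}. We conclude as above. \qed

\subsection{Proof of Corollary \ref{cor:finite}}

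Suppose that the projection of $\Gamma_Y$ to $\bU_V$ is not full. By Theorem \ref{thm:many}, $|P_1(V)|<4|G|$. Forgetting the other branch points does not change $W_V$. It changes the monodromy group only by finite index, because the forgetful map of pure braid groups is onto. What remains is determined by $V$ and by a tuple of fewer than $4|G|$ elements in the image of $G$. There are finitely many such data. \qed

\end{document}
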